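\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{enumerate,amsmath,amsthm,amssymb}
\newcommand{\s}{\mathsf}
\newcommand{\g}{\mathfrak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\cof}{cof}
\renewcommand{\hat}{\widehat}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Totally geodesic submanifolds of inhomogeneous nearly K\"ahler 6-manifolds]{Totally geodesic submanifolds of\\ inhomogeneous nearly K\"ahler 6-manifolds\\ and their $\mathsf{G}_2$-cones}
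\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C40, Secondary 53C25, 53C29, 35J96}
\keywords{Totally geodesic, nearly K\"ahler, K\"ahler angle, holonomy $\mathsf{G}_2$, Monge--Amp\`ere equation}

\begin{document}
\begin{abstract}
We construct compact simply connected nearly K\"ahler $6$-manifolds containing maximal totally geodesic surfaces that are neither $J$-holomorphic nor totally real. Their K\"ahler angles are dense in an interval, and one manifold can contain surfaces with arbitrarily many different angles. This answers questions of Lorenzo-Naveiro and Rodr\'iguez-V\'azquez in the negative. In contrast, we prove that in any complete strictly nearly K\"ahler $6$-manifold a proper totally geodesic submanifold of dimension at least three is Lagrangian or has constant curvature one, and that it is always Lagrangian in the presence of $3$-torus symmetry.
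\end{abstract}
\maketitle

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ is \textit{nearly K\"ahler} if $(\nabla_XJ)X=0$ for every tangent vector $X$. In dimension six, those which are not K\"ahler are called \textit{strictly} nearly K\"ahler. They are Einstein, and we always scale them so that $\operatorname{Ric}=5g$. They are then precisely the links of the Riemannian cones with holonomy contained in $\s{G}_2$, see~\cite{Bar}. There are four simply connected homogeneous examples~\cite{Butruille}. Foscolo and Haskins~\cite{FH} found two of cohomogeneity one, and Zhou~\cite{Zhou} has recently constructed infinitely many of cohomogeneity two.

A surface $\Sigma\subseteq M$ has \textit{K\"ahler angle} $\theta\in[0,\pi/2]$ if $|g(Je_1,e_2)|=\cos\theta$ for its orthonormal frames. The values $0$ and $\pi/2$ correspond to $J$-holomorphic and totally real surfaces. A proper totally geodesic submanifold is \textit{maximal} if it lies in no proper totally geodesic submanifold of higher dimension.

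Lorenzo-Naveiro and Rodr\'iguez-V\'azquez~\cite{LR} classified the totally geodesic submanifolds of the homogeneous examples. Outside the round sphere, they found that the maximal ones of dimension at least two are all $J$-holomorphic curves or Lagrangian, so that their cones are associative or coassociative. Thus a condition involving only the metric appeared to force compatibility with $J$. In~\cite[\S1]{LR} they ask whether these statements survive without homogeneity, and whether $0$ and $\pi/2$ remain the only possible K\"ahler angles. The only result in this direction that we know of is their theorem that there are no totally geodesic hypersurfaces unless $M$ has constant curvature~\cite[\S6.1]{LR}, which builds on~\cite{JMS}.

Our main result is that the answer is negative for surfaces, even among compact simply connected manifolds.

\begin{thmx}\label{th:A}
There is $\theta_0>0$ such that the following statements hold.
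\begin{enumerate}[\rm (i)]
\item For every nonempty open interval $I\subseteq(0,\theta_0)$ there is a compact simply connected strictly nearly K\"ahler $6$-manifold containing an embedded flat $2$-torus which is a maximal totally geodesic submanifold and has constant K\"ahler angle in $I$.
\item For every $n\geq1$ there is such a manifold containing $n$ maximal totally geodesic flat $2$-tori with pairwise different constant K\"ahler angles in $(0,\pi/2)$.
\end{enumerate}
All these manifolds have non-constant curvature and carry an effective action of $\s{T}^3$ by automorphisms.
\end{thmx}

In higher dimensions, most of the homogeneous picture does persist. Let $\g{aut}(M)$ be the Lie algebra of Killing fields that preserve $J$.

\begin{thmx}\label{th:B}
Let $\Sigma$ be a connected totally geodesic submanifold of dimension $d\leq5$ of a complete strictly nearly K\"ahler $6$-manifold $M$.
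\begin{enumerate}[\rm (i)]
\item If $d=2$, then $\Sigma$ has constant K\"ahler angle.
\item If $d\geq3$ and $\Sigma$ is not Lagrangian, then $\Sigma$ has constant curvature one and $\g{aut}(M)$ is isomorphic to a subalgebra of $\g{g}_2$.
\end{enumerate}
In particular, if $\s{T}^3$ acts effectively on $M$ by automorphisms and $d\geq3$, then $\Sigma$ is Lagrangian.
\end{thmx}

\begin{corx}\label{cor:C}
The cones over the manifolds of Theorem~\ref{th:A} have holonomy $\s{G}_2$ and contain three-dimensional maximal totally geodesic submanifolds that are not associative. All their proper totally geodesic submanifolds of dimension at least four are coassociative.
\end{corx}

We leave open whether the exceptional case in Theorem~\ref{th:B}(ii) can occur when $M$ has non-constant curvature, and whether one can take $\theta_0=\pi/2$.

To prove Theorem~\ref{th:A} we have to construct the ambient spaces. Moroianu and Nagy~\cite{MN} reduced the local geometry of nearly K\"ahler $6$-manifolds with $\s{T}^3$-symmetry to a Monge--Amp\`ere equation, and conjectured that the homogeneous $\s{S}^3\times\s{S}^3$ is the only compact example. Dixon~\cite{Dixon} studied the global structure and showed that the radial solutions do not give complete metrics. Zhou has announced further compact examples obtained by surgery, with the details of the proofs omitted~\cite[Table~1]{Zhou}. Our construction is independent of his. We rewrite the equation in terms of a support function on $\s{S}^3$, and interpret a radial solution as one with a uniform source along the equator. We then show that every centrally symmetric source which is close to this one in a weak norm can be prescribed. Suitable sums of Dirac masses yield compact manifolds, which we assemble by means of the ansatz of Madsen and Swann~\cite{MS}, each mass becoming a Gibbons--Hawking centre~\cite{GH}. This reverses the procedure known in physics as smearing. The totally geodesic tori are critical points of the area in a one-parameter family of $\s{T}^2$-orbits, and we create such critical points by moving the masses.

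\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the results that we use. Section~\ref{sec:high} deals with totally geodesic submanifolds of dimension at least three. In Section~\ref{sec:MA} we solve the Monge--Amp\`ere equation with sources. In Section~\ref{sec:examples} we construct the compact manifolds and their tori. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Nearly K\"ahler manifolds and their cones}\label{subsec:cones}
A strictly nearly K\"ahler $6$-manifold has an $\s{SU}(3)$-structure $(\omega,\psi_++i\psi_-)$ with $d\omega=3\psi_+$ and $d\psi_-=-2\omega^2$. Its cone $\hat M=(\R^+\times M,dr^2+r^2g)$ carries the parallel $\s{G}_2$-structure
\begin{equation}\label{eq:cone}
\phi=d(r^3\omega/3),\qquad \star\phi=-d(r^4\psi_-/4).
\end{equation}
Conversely, every parallel $\s{G}_2$-structure on a Riemannian cone arises in this way. If $M$ is compact, simply connected and not round, the holonomy of $\hat M$ is $\s{G}_2$, see~\cite{Bar}.

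For complete $M$ we use the following facts from~\cite[\S\S3 and~6.1]{LR}. Every totally geodesic submanifold of $M$ extends to a complete immersed one, and its cone is totally geodesic in $\hat M$. A totally geodesic submanifold of $\hat M$ that is somewhere tangent to $\partial_r$ is an open part of such a cone. One that is nowhere tangent to $\partial_r$ is locally a hypersurface in such a cone.

\subsection{Torus symmetry}
In the next two statements, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$ whenever all three indices occur.

\begin{theorem}[Moroianu--Nagy~\cite{MN}]\label{th:MN}
Let $u(\mu)$ be a smooth function on an open subset of $\R^3$ such that $C:=D^2u$ is positive definite, $\varepsilon^2:=\frac83(u-\mu\cdot\nabla u)$ is positive, and
\begin{equation}\label{eq:MN}
\det C=\varepsilon^2+C(\mu,\mu).
\end{equation}
Then $\mu$ is locally a coordinate system on the orbit space of a strictly nearly K\"ahler $6$-manifold with commuting infinitesimal automorphisms $\xi_1,\xi_2,\xi_3$. Their Gram matrix is $C$, and $\omega(\xi_i,\xi_j)=\mu_k$, $(\psi_++i\psi_-)(\xi_1,\xi_2,\xi_3)=i\varepsilon$.
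\end{theorem}

The positivity condition of~\cite{MN} is that $C+i\hat\mu$ be positive definite, where $\hat\mu$ is the skew matrix associated with $\mu$. It holds because $\det(C+is\hat\mu)=\det C-s^2C(\mu,\mu)>0$ for $0\leq s\leq1$.

Now let $\hat V$ be a positive definite $3\times3$ matrix depending on $(\nu,m)\in\R^3\times\R$, and let $W=\cof\hat V$ be its cofactor matrix. With $\partial_i=\partial/\partial\nu_i$ and $*d\nu_i=d\nu_j\wedge d\nu_k$, put
\begin{equation}\label{eq:F}
F_i=\sum_l(\partial_jW_{kl}-\partial_kW_{jl})\,d\nu_l\wedge dm+\sum_l\partial_m\hat V_{il}\,{*d\nu_l}.
\end{equation}

\begin{theorem}[Madsen--Swann {\cite[\S3]{MS}}]\label{th:MS}
Suppose that $\sum_i\partial_i\hat V_{il}=0$ for all $l$ and that $dF=0$. If $\zeta$ is a connection with curvature $F$ on a principal $\s{T}^3$-bundle, then
\begin{equation}\label{eq:phi}
\phi=-\det\hat V\,d\nu_1\wedge d\nu_2\wedge d\nu_3+dm\wedge\sum_{i,l}W_{il}\,d\nu_i\wedge\zeta_l+\sum_{(i,j,k)}\zeta_i\wedge\zeta_j\wedge d\nu_k
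\end{equation}
is a parallel $\s{G}_2$-structure with metric $\hat V^{-1}(\zeta,\zeta)+W(d\nu,d\nu)+\det\hat V\,dm^2$.

Conversely, let a parallel $\s{G}_2$-structure have pointwise independent commuting infinitesimal automorphisms $\xi_1,\xi_2,\xi_3$, and invariant functions with $d\nu_k=\phi(\xi_i,\xi_j,\cdot)$ and $dm=\star\phi(\xi_1,\xi_2,\xi_3,\cdot)$. Then it is locally of this form.
\end{theorem}

\subsection{A regularity lemma}
We need a standard consequence of elliptic theory, and include the argument.

\begin{lemma}\label{lemma:smooth}
Let $\phi$ be a locally H\"older continuous $\s{G}_2$-structure such that $d\phi=0$ and $d{\star\phi}=0$ weakly. Then the harmonic charts of its metric form a smooth atlas in which $\phi$ is smooth.
\end{lemma}

\begin{proof}
Harmonic charts exist and are of class $C^{1,\alpha}$ for some $\alpha>0$, see~\cite[Chapter~3, \S9]{Taylor}. Weak closedness of continuous forms is invariant under $C^1$ diffeomorphisms. So in such a chart $\phi$ is a continuous weak solution of
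\[
d\phi=0,\qquad d{\star\phi}=0,\qquad \partial_i(\sqrt{\det g}\,g^{ij})=0,
\]
which is a system of the form $\partial_iE^i(\phi)=0$ with smooth maps $E^i$.

Its linearization at a constant $\s{G}_2$-structure has injective symbol. Indeed, suppose that $\dot\phi=a\cos\langle\xi,x\rangle$ solves it, with $\xi\neq0$. The tensor $\nabla\phi$ depends linearly on $(d\phi,d{\star\phi})$ by~\cite{FG}, and the Ricci tensor depends linearly on $\nabla^2\phi$. Hence both have vanishing first variation. In harmonic gauge the variation of the Ricci tensor is $\frac12|\xi|^2\dot g$, so $\dot g=0$. The variation of $\nabla\phi$ is then the ordinary derivative of $\dot\phi$, so $a=0$.

On a small ball, the difference quotients of $\phi$ solve linear systems in divergence form whose coefficients are uniformly close to constant ones with injective symbol. They are bounded in $W^{-1,q}$, so the elliptic estimate bounds them locally in $L^q$ for each $q<\infty$. Thus $\phi\in W^{1,q}_{\mathrm{loc}}$, and differentiating the system repeatedly gives smoothness. The transition maps are harmonic for a smooth metric, hence smooth.
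\end{proof}

\section{Totally geodesic submanifolds of dimension at least three}\label{sec:high}

In this section $M$ is any complete strictly nearly K\"ahler $6$-manifold.

\begin{proposition}\label{prop:sphere}
A connected totally geodesic submanifold $\Sigma$ of $M$ of dimension $3$, $4$ or $5$ is Lagrangian or has constant curvature one.
\end{proposition}

\begin{proof}
If $\dim\Sigma=5$, then $M$ has constant curvature one by~\cite[\S6.1]{LR}. Otherwise, we may assume that $\Sigma$ is complete and simply connected. The tangent and normal bundles of $\hat\Sigma$ are parallel. If $\dim\Sigma=3$ and $\Sigma$ is not Lagrangian, then $\phi$ restricts to a nonzero parallel $3$-form on $\hat\Sigma$, whose Hodge dual gives a parallel vector field. If $\dim\Sigma=4$, the cross product of an oriented orthonormal normal frame is a parallel unit vector field tangent to $\hat\Sigma$.

Write this field along $r=1$ as $f\partial_r+Y$. Being parallel, it satisfies $Y=\operatorname{grad}f$ and $\nabla^2f=-fg$. As $f\not\equiv0$, Obata's theorem~\cite{Obata} shows that $\Sigma$ is a unit sphere.
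\end{proof}

\begin{proposition}\label{prop:aut}
If $M$ has a three-dimensional totally geodesic submanifold $\Sigma$ of constant curvature one, then $\g{aut}(M)$ is isomorphic to a subalgebra of $\g{g}_2$.
\end{proposition}

\begin{proof}
We use two facts about a $4$-plane $P\subseteq\R^7$. First, an element of $\g{g}_2$ that vanishes on $P$ is zero, because $P$ generates the octonions. Second, the orthogonal projection $\g{g}_2\to\g{so}(P)$ is onto, because the nonzero elements of $\g{g}_2^\perp=\{\iota_v\phi:v\in\R^7\}$ have rank six.

We may assume that $\Sigma$ is an immersed unit sphere, so $\hat\Sigma=\R^4\setminus\{0\}$. For $Y,Y'$ tangent to $\hat\Sigma$, the curvature $\hat R(Y,Y')\in\g{g}_2$ vanishes on $T\hat\Sigma$, so it is zero. Parallel transport therefore identifies $T\hat M|_{\hat\Sigma}$ with a fixed $\R^7$, and $\hat\Sigma$ with $P\setminus\{0\}$ for a $4$-plane $P$.

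An element $X\in\g{aut}(M)$, lifted to the cone, preserves $\phi$, so $\hat\nabla X$ takes values in $\g{g}_2$. Along $\hat\Sigma$ it is a map $P\setminus\{0\}\to\R^7$, homogeneous of degree one. We claim that this map is linear.

Its tangential part is a Killing field, hence an element of $\g{so}(P)$. By the second fact we can subtract an element of $\g{g}_2$ from $X$ to obtain a normal field $N$. At each point $dN$ is the restriction of an element of $\g{g}_2$. Hence $\iota_N\phi$ and $\iota_N{\star\phi}$ restrict to closed forms on $P\setminus\{0\}$.

Since $\dim\Lambda^2P^\perp=3$, there is a unit vector $\partial_s\in P$ such that $\iota_{\partial_s}\phi$ vanishes on $P^\perp$. We can thus write $\R^7=\R\partial_s\oplus\C^3$ and $P=\R\partial_s\oplus\R^3$, with
\[
\phi=ds\wedge\omega_0+\operatorname{Re}(e^{i\tau}\Omega_0),\qquad \star\phi=\tfrac12\omega_0^2-ds\wedge\operatorname{Im}(e^{i\tau}\Omega_0)
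\]
for the standard forms $\omega_0,\Omega_0$ and some $\tau\in\R$. Write $N=iv$, with $v$ taking values in $\R^3$. The two closed forms are $ds\wedge v^\flat-\sin\tau\,{*v^\flat}$ and $\cos\tau\,ds\wedge{*v^\flat}$, where $*$ refers to $\R^3$. Therefore $\operatorname{div}v=0$ and $\operatorname{curl}v=-\sin\tau\,\partial_sv$, which gives
\[
\Delta_{\R^3}v+\sin^2\tau\,\partial_s^2v=0.
\]
If $\sin\tau\neq0$, the singularity at the origin is removable, and $v$ is linear by homogeneity. If $\sin\tau=0$, then for $s\neq0$ the function $v(s,\cdot)$ is harmonic with linear growth, hence affine. By homogeneity $v$ is linear on each half-space $\pm s>0$. The two linear maps agree because $v$ is smooth on $P\setminus\{0\}$. This proves the claim.

By the first fact, $\hat\nabla X$ equals a constant $A_X\in\g{g}_2$ along $\hat\Sigma$, and $X(x)=A_Xx$ there. A Killing field is determined by its value and derivative at a point, so $X\mapsto A_X$ is injective. Finally, $[X,X']=\hat\nabla_XX'-\hat\nabla_{X'}X$ gives $A_{[X,X']}=-[A_X,A_{X'}]$ on $P$, and hence on $\R^7$.
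\end{proof}

\begin{remark}
If $M$ is homogeneous, the identity $X(x)=A_Xx$ shows that the subalgebra is transitive on $\s{S}^6$. It is then all of $\g{g}_2$, and $M$ has constant curvature. This recovers, without a case analysis, the result of~\cite{LR} that proper totally geodesic submanifolds of dimension at least three in the other homogeneous examples are Lagrangian.
\end{remark}

\section{A Monge--Amp\`ere equation with sources}\label{sec:MA}

\subsection{The equation}
Write points of $\R^4$ as $(x,t)\in\R^3\times\R$. The \textit{equator} of $\s{S}^3$ is the sphere $\s{S}^2=\{t=0\}$, and the \textit{poles} are the points with $x=0$. Let $H$ be a function on $\s{S}^3$, even in $x$ and in $t$, extended to be homogeneous of degree one. Put
\[
T=t^{-1}\partial_t,\qquad w=TH,\qquad h=-Tw,\qquad\text{so that}\quad H_{tt}=w-t^2h.
\]
By homogeneity, $\cof D^2H=K\,(x,t)\otimes(x,t)$ for a function $K$. We call $H$ \textit{admissible} if $w>0$ and $D^2H$ is positive definite on $(x,t)^\perp$. Our equation is
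\[
\cM(H):=K/w^4-w-t^2h/3=0.
\]

Near a point of the equator we rotate $\R^3$ so that the point becomes $e_3$, and we work with $G(x_1,x_2,t)=H(x_1,x_2,1,t)$. We call this a \textit{chart}. In a chart, the indices $a,b$ run over $\{1,2\}$, the indices $i,j$ run over $\{1,2,t\}$, and $K=\det D^2G$.

For admissible $H$ and $t\neq0$, define $V=w(D^2_xH)^{-1}-t^{-2}x\otimes x$, which is homogeneous of degree zero. In a chart, Euler's relation gives $D_x^2H(e_a,x)=-t^2w_a$ and $D^2_xH(x,x)=t^2G_{tt}$. It follows that
\begin{equation}\label{eq:V}
V=w\,\Theta^{ab}f_a\otimes f_b+\frac{h}{G_{tt}}\,x\otimes x,\qquad f_a=e_a+\frac{w_a}{G_{tt}}\,x,
\end{equation}
where $(\Theta^{ab})$ is the inverse of $(G_{ab}-G_{at}G_{bt}/G_{tt})$. Thus $V$ is smooth wherever $H$ is, including on the equator, and it is positive definite where $h>0$.

\begin{lemma}\label{lemma:dictionary}
Let $H$ be an admissible solution of $\cM(H)=0$, smooth and with $h>0$ on an open set $O\subseteq\s{S}^3$ invariant under $t\mapsto-t$. On $\R^+\times O$ put
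\[
\nu=\frac{r^3wx}{3},\qquad m=\frac{r^4wt}{2\sqrt3},\qquad \hat V=r^{-2}V.
\]
Then $(\nu,m)$ are local coordinates, $\hat V$ satisfies the hypotheses of Theorem~\ref{th:MS}, and $F$ is pulled back from $O$. If $\zeta$ is also pulled back from $O$, then \eqref{eq:phi} defines a $\s{G}_2$-cone with radial function $r$. On its link, the generators $\xi_i$ have Gram matrix $V^{-1}$, and $\omega(\xi_1,\xi_2)=wx_3$.
\end{lemma}

\begin{proof}
The map $(\mu,s)=(wx,wt)$ parametrizes part of the hypersurface $\{w=1\}$. The field $3x\cdot\partial_x+4t\partial_t$ is transverse to it, since it sends $w$ to $-3w-t^2h<0$. So $(\nu,m)$ are local coordinates.

For $t>0$ let $y=\nabla_xH$, and note that $s=H_t$. Euler's relation gives $\mu\cdot dy+s\,ds=0$. On the slice $t=1$ we have $dy=D^2_xH\,dx$ and $dw=-x\cdot dy$, so $d\mu=V\,dy$. The function $u=\mu\cdot y+s^2/2$ satisfies $du=y\cdot d\mu$. As a function of $\mu$ it thus has $C=V^{-1}$ and $\varepsilon^2=4s^2/3$. With $q=H_{tt}/w$, the identity $\det D^2_xH=t^2K$ yields
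\[
\det V=\frac{w^3(1-q)}{t^2K},\qquad(\cof V)(\mu,\mu)=\frac{w^5q}{K}.
\]
Hence \eqref{eq:MN} is equivalent to $3K=w^5(4-q)$, which is $\cM(H)=0$.

For $t>0$ we can therefore apply Theorem~\ref{th:MN}, and then the converse part of Theorem~\ref{th:MS} to the cone. By \eqref{eq:cone}, its functions $\nu$ and $m$ are $r^3\mu/3$ and $r^4\varepsilon/4$. So $\hat V$ satisfies the required equations. Since $\partial_r$ is orthogonal to the orbits, $F$ is pulled back from $O$, and $W(d\nu,d\nu)+\det\hat V\,dm^2=dr^2+r^2g_O$ for a metric $g_O$ on $O$. These identities hold for $t<0$ by reflection, which changes the sign of $F$, and for $t=0$ by continuity. Finally, $\omega(\xi_1,\xi_2)=\phi(\xi_1,\xi_2,\partial_r)=\partial_r\nu_3$ at $r=1$.
\end{proof}

\subsection{The source operator}
Fix $p=12/5$. In dimension three, $W^{1,p}\subseteq L^{12}$, and $W^{2,p}\subseteq C^{0,3/4}$ is an algebra. All function spaces on $\s{S}^3$ below consist of elements that are even in $x$ and in $t$. Let $\cX=W^{4,p}(\s{S}^3)$. For even $f$ we have $Tf(x,t)=\int_0^1f_{tt}(x,st)\,ds$, so $T\colon W^{k,p}\to W^{k-2,p}$ is bounded for $k\geq2$. Thus $w\in W^{2,p}$ and $h\in L^p$ for $H\in\cX$. The admissible functions form an open subset of $\cX$, on which $\cM$ is a smooth map to $W^{2,p}$.

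For smooth admissible $H$ define
\[
\cS(H)=w^{-3}\,T\bigl(w^3\,T\cM(H)\bigr).
\]
We will see that $\cS$ extends to $\cX$. The extension need not vanish on solutions of $\cM(H)=0$, and it measures their failure to be smooth along the equator.

In a chart, let $\Gamma=(G_{ab})$ and $(c^{ab})=\cof\Gamma$, and put
\[
\kappa=\frac{\det\Gamma+w^4/3}{w},\qquad S=\frac{c^{ab}w_aw_b}{w},\qquad Z=\kappa h+S,\qquad S_1=\frac{w_{22}w_1^2-2w_{12}w_1w_2+w_{11}w_2^2}{w}.
\]
Let $(a^{ij})$ be the positive definite matrix obtained from $\cof D^2G$ by adding $w^4/3$ to the $tt$ entry. Using $G_{at}=tw_a$ and $G_{tt}=w-t^2h$, we find $a^{tj}w_j=-twZ$ and
\begin{align}
w^4\cM&=\det D^2G+\tfrac13w^4G_{tt}-\tfrac43w^5,\label{eq:G}\\
T(w^4\cM)&=a^{ij}w_{ij}-2wZ-\tfrac43w^3(G_{tt}-5w)h,\label{eq:w}\\
w^3\cM&=\det\Gamma-w^4-t^2Z,\label{eq:P}\\
TS&=S_1+(hS-2c^{ab}h_aw_b)/w.\label{eq:TS}
\end{align}
We have $w^3\cS=T^2(w^3\cM)+3T(hw^2\cM)$. Insert \eqref{eq:P} and the identities
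\begin{gather*}
T^2\det\Gamma=2\det(w_{ab})-c^{ab}h_{ab},\qquad T^2(t^2Z)=Z_{tt}+3TZ,\\
3Z+T(w^4)=3hw^2\cM+3t^2hZ/w+3S.
\end{gather*}
The result is
\begin{equation}\label{eq:S}
-w^3\cS=Z_{tt}+c^{ab}h_{ab}-2\det(w_{ab})+3(2+t\partial_t)(hZ/w)+3TS.
\end{equation}
Since $\partial_ac^{ab}=0$ and $th=-w_t$, this can be written as
\begin{equation}\label{eq:h}
-w^3\cS=\partial_t^2(\kappa h)+\partial_a\partial_b(c^{ab}h)+\partial_t^2S+\partial_iR^i+R,
\end{equation}
where $R^t=-3w_tZ/w$, $R^a=-6hc^{ab}w_b/w$, and
\[
R=-2\det(w_{ab})+3S_1+3h(Z+S)/w+6hc^{ab}(\log w)_{ab}.
\]
For $H\in\cX$, H\"older's inequality gives $S\in L^6$, $R^i\in L^2$ and $R\in L^{6/5}$. So the last three terms of \eqref{eq:h} lie in $W^{-2,6}$. Consequently $\cS$ extends uniquely to a smooth map from the admissible part of $\cX$ to $W^{-2,p}(\s{S}^3)$. By continuity, \eqref{eq:G}, \eqref{eq:w} and \eqref{eq:h} hold for the extension, and so does the defining formula for $\cS$ away from the equator.

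Let $\cY\subseteq W^{-2,p}(\s{S}^3)$ be the subspace of distributions supported on the equator. If $\cM(H)=0$, then $\cS(H)\in\cY$, and we call it the \textit{source} of $H$. The dual exponent $p'=12/7$ exceeds $3/2$, so $W^{2,p'}$ embeds compactly in $C^0$. Hence $\cY$ contains the finite even measures on $\s{S}^2$, and
\begin{equation}\label{eq:weak}
\text{a weakly convergent sequence of such measures converges in the norm of }\cY.
\end{equation}

If an admissible $H\in\cX$ is smooth on each closed hemisphere, then $\kappa$ and $S$ are $C^{1,1}$, while $h$ and $R^i$ are Lipschitz. So \eqref{eq:h} and \eqref{eq:P} give
\begin{equation}\label{eq:jump}
\cS(H)=-\Bigl(\frac83+\frac{2\cM(H)}{w}\Bigr)\,h_t(\cdot,0^+)\,\delta(t)+\text{a bounded function}.
\end{equation}

\subsection{The rotationally symmetric solution}

\begin{lemma}\label{lemma:radial}
There is an admissible $\s{O}(3)$-invariant solution $H_0\in\cX$ of $\cM(H_0)=0$, analytic on each closed hemisphere and with $h>0$, whose source $\sigma_0$ is a positive multiple of the area measure of $\s{S}^2$.
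\end{lemma}

\begin{proof}
We look for a radial solution $u$ of \eqref{eq:MN}. Write $w=|\mu|$, in agreement with $\mu=wx$ on the slice $|x|=1$, and put
\[
\varrho=u'(w),\qquad A=\varrho/w,\qquad b=u''/A,\qquad z=w^2/A^2.
\]
Then \eqref{eq:MN} says $\varepsilon^2=A^3b(1-z)$, while $d\varepsilon^2/dw=-\frac83wAb$. These equations are equivalent to
\begin{equation}\label{eq:ODE}
w\frac{dz}{dw}=2z(2-b),\qquad w\frac{db}{dw}=b\Bigl(3(1-b)-\frac{2z(b-2/3)}{1-z}\Bigr),
\end{equation}
and $u=w\varrho+3\varepsilon^2/8$ is recovered from a solution.

The point $(z,b)=(0,1)$ is a saddle with eigenvalues $2$ and $-3$. Its unstable curve is an analytic graph $b=1-2z/15+\cdots$, on which we take the solution $z=w^2+\cdots$, analytic in $w^2$. The lines $b=1$ and $b=2/3$ are barriers, so this solution continues over $0<z<1$ with $2/3<b<1$. Put $\eta=\sqrt{1-z}$ and $b=2/3+\eta k$. Then
\[
\frac{dk}{d\eta}=\frac{3}{2-b}\Bigl(k^2-\frac{b(1-b)}{z}\Bigr),\qquad \frac{d\log w}{d\eta}=-\frac{\eta}{z(2-b)}.
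\]
As $\eta$ decreases to $0$, the positive function $k$ stays bounded, since $dk/d\eta$ is bounded below. It stays away from zero, since $dk/d\eta<0$ when $k$ and $\eta$ are small. So $k$ and $w$ extend analytically to $\eta=0$, with $k(0)>0$.

On $|x|=1$ define $t=\sqrt3\,\varepsilon/(2w)$ and $H_0=\varrho+t^2w$. As $w$ increases, $t$ decreases from $\infty$ to $0$, and $t/\eta$ is positive and analytic near $\eta=0$. We have $\partial_tH_0=tw$, so $w$ has its previous meaning, and $h=-w_t/t$ is positive and analytic for $t\geq0$. Hence the even extension of $H_0$ is $C^{4,1}$ near the equator. It is analytic at the poles because $u$ is analytic at $0$, and there $h=w>0$. The computation in Lemma~\ref{lemma:dictionary}, read backwards, shows that $H_0$ is an admissible solution for $t>0$ with $V=(D^2u)^{-1}$. It is also admissible on the equator, where $\Gamma=\varrho\operatorname{Id}$ and $G_{tt}=w$ at the centre of a chart.

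By \eqref{eq:V}, $h=G_{tt}/(Ab)$. At $t=0^+$ the derivatives of $G_{tt}$ and $A$ vanish, and $b_t>0$ because $k(0)>0$. So $h_t(0^+)<0$, and \eqref{eq:jump} gives the statement about the source.
\end{proof}

\subsection{Prescribing the source}

\begin{proposition}\label{prop:IFT}
There are a ball $\cU\subseteq\cY$ about $\sigma_0$ and a continuous map $\sigma\mapsto H_\sigma$ from $\cU$ to the admissible part of $\cX$, such that $H_{\sigma_0}=H_0$, $\cM(H_\sigma)=0$ and $\cS(H_\sigma)=\sigma$. Every element of $\s{O}(3)$ that preserves $\sigma$ preserves $H_\sigma$.
\end{proposition}

\begin{proof}
Let $E\subseteq W^{2,p'}$ be the kernel of the trace map on the equator, which is a complemented subspace. By evenness the normal derivatives of its elements also have zero trace. So $E$ is the closure of the test functions supported off the equator, and $\cY$ is its annihilator. Hence there is a bounded projection $\Pi\colon W^{-2,p}\to\cY$.

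We show that the derivative $L$ of $(\cM,\Pi\cS)$ at $H_0$ is an isomorphism $\cX\to W^{2,p}\times\cY$. The proposition then follows from the inverse function theorem, the last sentence being a consequence of local uniqueness. Dots denote first variations, and all other quantities refer to $H_0$.

\textit{Step 1: $L$ has closed range.} Off the equator, $\dot\cS=w^{-3}T(w^3T\dot\cM)$. For $\chi\in E$, Hardy's inequality gives $\|\partial_t(\chi/t)\|_{L^{p'}}\leq C\|\chi\|_{W^{2,p'}}$ in each chart. So the restriction of $\dot\cS$ to $E$ is bounded by $C\|\dot\cM\|_{W^{2,p}}$, and therefore $\|\dot\cS\|_{W^{-2,p}}\leq C\|L\dot H\|$.

Now linearize \eqref{eq:h}. Since $H_0\in C^{4,1}$, we get
\[
\partial_t^2(\kappa\dot h)+\partial_a\partial_b(c^{ab}\dot h)=-w^3\dot\cS-3w^2\dot w\,\sigma_0+B\dot H,
\]
with $B\colon\cX\to W^{-1,p}$ bounded. The last two terms are compact operators into $W^{-2,p}$. Up to compact terms, elliptic estimates thus bound $\dot h$ in $L^p$ by $\|L\dot H\|$. The linearization of \eqref{eq:w} then bounds $\dot w$ in $W^{2,p}$, and that of \eqref{eq:G} bounds $\dot G$ in $W^{4,p}$. Away from the equator, $\dot H\mapsto\dot\cM$ is elliptic with smooth coefficients. Hence $\|\dot H\|_\cX\leq C\|L\dot H\|+\|B'\dot H\|$ with $B'$ compact, and the range is closed.

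\textit{Step 2: separation of variables.} Let $Y$ be a spherical harmonic on $\s{S}^2$ of even degree $l$, put $\lambda_l=l(l+1)-2$, and let $\dot H=f(t)Y(x)$ on $|x|=1$. On the axis $x=e_3$ of a chart we have $\Gamma=\varrho\operatorname{Id}$ and $\operatorname{tr}\dot\Gamma=-(\lambda_lf+2tf_t)Y$. So \eqref{eq:G} gives
\begin{equation}\label{eq:mode}
w^4\dot\cM=\Bigl(\bigl(\varrho^2+\tfrac13w^4\bigr)f_{tt}-G_{tt}\varrho\,(\lambda_lf+2tf_t)+\tfrac43w^3(G_{tt}-5w)\frac{f_t}{t}\Bigr)Y.
\end{equation}
At $t=0$ we have $\varrho=w^2$. After division by the leading coefficient, the operator takes the form $f_{tt}-(4+O(t^2))f_t/t+(\mathrm{const}+O(t^2))f$, with exponents $0$ and $5$.

Prescribe $\dot\cM$ to be a polynomial on $\s{S}^3$ of this separated form. There is a separated solution that is smooth near the pole, and it continues to all $t>0$. By the Frobenius method it is $f_1+f_2\,t^5\log t$ near $t=0$, with $f_1,f_2$ analytic and no terms in $t$ or $t^3$. Its even extension lies in $\cX$. Thus $\dot H\mapsto\dot\cM$ has dense range in $W^{2,p}$.

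\textit{Step 3: the homogeneous equation.} We claim that, for each $l$, the solutions of $\dot\cM=0$ that are regular at the pole are the multiples of one function $f$, that its even extension lies in $\cX$ and is smooth for $t\geq0$, and that
\begin{equation}\label{eq:nondeg}
\partial_tT^2f(0^+)\neq0.
\end{equation}
On $|x|=1$ we have $\varrho=H_0-t\partial_tH_0$, so $T\varrho=-G_{tt}$ and $T^2\varrho=3h+th_t$. The equation $\cM=0$ is invariant under $\s{SL}(3,\R)$ acting on $x$, and under $H\mapsto c^{-4}H(x,ct)$. This provides the solutions $f=\varrho$ for $l=2$ and $f=3H_0+\varrho$ for $l=0$. For these, the left side of \eqref{eq:nondeg} is $4h_t(0^+)$ and $h_t(0^+)$, respectively.

Use $\varrho$ as the variable, with primes denoting $d/d\varrho$. The coefficients of $f''$ and $f$ are read off from \eqref{eq:mode}, and that of $f'$ is determined by the solution for $l=2$. The equation becomes
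\[
Pf''+4\varrho f'=\lambda_lf,\qquad P=\frac{4t^2w^5}{3\varrho}=\varrho^2b(1-z).
\]
At the pole $\varrho=0$ the exponents are $l-1$ and $-l-2$. Up to a factor, the regular solution is $f=\varrho^{l-1}(1+\cdots)$, with a power series in $\varrho^2$ in parentheses. Since $\varrho\,d/d\varrho=b^{-1}w\,d/dw$, the system \eqref{eq:ODE} gives
\[
P'=\varrho\bigl(3-\tfrac{17}{3}z-b(1-z)\bigr),\qquad P''=2b(1-z)-\tfrac{34}{3}\,z\,(2-b)/b\leq2.
\]
Let $l\geq4$, so that $\lambda_l\geq18$. The function $v=f''$ satisfies
\begin{equation}\label{eq:v}
Pv''+(2P'+4\varrho)v'=(\lambda_l-8-P'')\,v.
\end{equation}
Both $v$ and $v'$ are positive for small $\varrho>0$. At a first zero of $v'$, equation \eqref{eq:v} would give $v''>0$, which is impossible. So $f'$, $v$ and $v'$ are positive for all $t>0$.

Near $t=0$ we have $P=\frac43w^3t^2(1+O(t^2))$, $2P'+4\varrho=-\frac43w^2+O(t)$ and $\varrho_t=-tG_{tt}$. When \eqref{eq:v} is written in the variable $t$, the terms in $v_t/t$ therefore cancel, and the equation is nonsingular at $t=0$. So $v$ is smooth for $t\geq0$, with $v_t(0^+)\leq0$. Integrating twice, $f$ is smooth for $t\geq0$ and has no terms in $t$ or $t^3$. From $T^2f=v\,(T\varrho)^2+f'\,T^2\varrho$ we obtain
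\[
\partial_tT^2f(0^+)=w^2v_t(0^+)+4f'h_t(0^+)<0.
\]
This proves the claim.

\textit{Step 4: conclusion.} By \eqref{eq:jump} and \eqref{eq:nondeg}, the solution of Step 3 satisfies $L\dot H=(0,c\,Y\delta(t))$ with $c\neq0$. An element of $\ker L$ has $\dot\cM=0$, hence $\dot\cS\in\cY$, hence $\dot\cS=0$. These two equations are $\s{O}(3)$-invariant, so each of its spherical harmonic components satisfies them and must vanish. Thus $L$ is injective. The distributions $Y\delta(t)$ span a dense subspace of $\cY$, because their annihilator is $E$. By Step 1 the range contains $\{0\}\times\cY$. By Step 2 it is then dense, and so $L$ is onto.
\end{proof}

\subsection{Point sources}
Call $\sigma\in\cU$ \textit{atomic} if it is a finite positive combination of Dirac masses. In a chart centred at an atom, let $\rho=|(x_1,x_2,t)|$. We write $f=O(\rho^s)$ if $|D^kf|\leq C_k\rho^{s-k}$ near the origin for all $k\geq0$.

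\begin{lemma}\label{lemma:asymptotics}
If $\sigma$ is atomic, then $H_\sigma$ is smooth away from the atoms and analytic away from the equator. In a chart centred at an atom of mass $\lambda$, put $w_0=w(0)$ and $V_0=w_0\Gamma(0)^{-1}$. Then
\[
D^2G=D^2G(0)+O(\rho^{2/3}),\qquad w=w_0+O(\rho^{2/3}),\qquad h=h_*+O(\rho^{-2/3}),
\]
where $h_*>0$ is the solution, homogeneous of degree $-1$, of
\begin{equation}\label{eq:hstar}
\bigl(\tfrac43\partial_t^2+V_0^{ab}\partial_a\partial_b\bigr)h_*=-\lambda\delta_0.
\end{equation}
\end{lemma}

\begin{proof}
Off the equator, $H_\sigma$ is a $C^{2,3/4}$ solution of an analytic elliptic equation, so it is analytic. In a chart, away from the atoms, the left sides of \eqref{eq:h}, \eqref{eq:w} and \eqref{eq:G} vanish. We regard these, in this order, as elliptic equations for $h$, $w$ and $G$ with H\"older continuous leading coefficients.

The last three terms of \eqref{eq:h} lie in $W^{-2,6}$, so locally $h\in L^6$. Then \eqref{eq:w} gives $w\in W^{2,6}$. Differentiating \eqref{eq:G} twice and using $D^3G,Dw\in L^{12}$ gives $G\in W^{4,6}$. If $(G,w,h)\in W^{k+4,6}\times W^{k+2,6}\times W^{k,6}$ for some $k\geq0$, then the last three terms of \eqref{eq:h} lie in $W^{k-1,6}$, and the same three steps replace $k$ by $k+1$. So $G$ is smooth. The interior bounds depend only on $\|G\|_{W^{4,p}}$ and on positive lower bounds for $w$ and $D^2G$.

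At an atom, subtract the affine part of $G$ and let $G_2$ be its quadratic Taylor polynomial. The functions $s^{-2}G(s\,\cdot)$ solve the same equations on a fixed annulus. As $s\to0$ they are bounded in $W^{4,p}$, hence in every $C^k$ on a smaller annulus. They differ from $G_2$ by at most $Cs^{3/4}$ in $C^0$, and so by at most $C_ks^{2/3}$ in $C^k$, by interpolation. This gives the first two estimates, as well as $h=O(\rho^{-4/3})$.

By \eqref{eq:P}, $\det\Gamma(0)=w_0^4$. Hence $\kappa(0)=\frac43w_0^3$ and $c^{ab}(0)=w_0^3V_0^{ab}$. Freeze these coefficients in \eqref{eq:h}. The remaining terms are derivatives of order $k\leq2$ of functions that are $O(\rho^{k-8/3})$. Since $8/3<3$, as distributions they are integrable functions, and they are $O(\rho^{-8/3})$. So the operator in \eqref{eq:hstar} sends $h-h_*$ to such a function. Its Newtonian potential is $O(\rho^{-2/3})$, which proves the last estimate.
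\end{proof}

The function $h$ is close to that of $H_0$ only in $L^p$, so its positivity requires an argument.

\begin{lemma}\label{lemma:positive}
After shrinking $\cU$, we have $h>0$ away from the atoms for every atomic $\sigma\in\cU$.
\end{lemma}

\begin{proof}
We work in finitely many charts covering a thin fixed neighbourhood of the equator, away from the atoms. Constants are independent of $\sigma$. Put
\[
\beta=1+|D^3G|+|Dw|,\qquad\gamma=\beta^2+|D^4G|+|D^2w|+|h|,
\]
so that $\|\gamma\|_{L^p}\leq C$. From $tw=G_t$, $th=-w_t$ and $t^2h=w-G_{tt}$ we get
\begin{equation}\label{eq:bounds}
|tDw|+t^2|h|\leq C,\qquad|th|+|tD^2w|+t^2|Dh|\leq C\beta,\qquad|tDh|\leq C\gamma.
\end{equation}
Write $\equiv$ for equality up to terms bounded by $C(\beta|Dh|+\gamma|h|)$. By \eqref{eq:TS} and \eqref{eq:bounds},
\begin{gather*}
(\kappa h)_{tt}\equiv\kappa h_{tt},\qquad(2+t\partial_t)(hZ/w)\equiv0,\qquad TS\equiv S_1,\\
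t\partial_tTS\equiv-\frac{t^2}{w}\bigl(h_{22}w_1^2-2h_{12}w_1w_2+h_{11}w_2^2\bigr)-\frac{2t}{w}c^{ab}w_bh_{at}.
\end{gather*}
Define $N_{ab}=w_{ab}-2w_aw_b/w$ and $\Gamma'_{ab}=G_{ab}-G_{at}G_{bt}/w$. Then $\det N=\det(w_{ab})-2S_1$. Since $S_{tt}=TS+t\partial_tTS$, equation \eqref{eq:S} becomes
\[
\alpha^{ij}h_{ij}\equiv2\det N,\qquad\text{where}\quad\alpha^{tt}=\kappa,\quad(\alpha^{ab})=\cof\Gamma',\quad\alpha^{at}=-c^{ab}G_{bt}/w.
\]
As $G_{at}$ vanishes on the equator, $\Gamma'$ and $(\alpha^{ij})$ are uniformly positive definite if the neighbourhood is thin. Also $|D\alpha^{ij}|\leq C\beta$.

Applying $T$ to \eqref{eq:P} and using \eqref{eq:TS} gives
\[
\alpha^{ab}N_{ab}=c^{ab}w_{ab}-2S-t^2S_1=(2\kappa-4w^3)h+t(\kappa h)_t+t^2(hS-2c^{ab}h_aw_b)/w.
\]
By \eqref{eq:bounds}, the square of the right side is $\equiv0$. For symmetric $2\times2$ matrices we have $4\det\Gamma'\det N\leq(\alpha^{ab}N_{ab})^2$. We conclude that
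\begin{equation}\label{eq:super}
\alpha^{ij}h_{ij}\leq C(\beta|Dh|+\gamma|h|).
\end{equation}

If $\cU$ is small, then $h=(w-H_{tt})/t^2$ is positive outside a thinner neighbourhood of the equator, by Lemma~\ref{lemma:radial}. It is positive near the atoms by Lemma~\ref{lemma:asymptotics}. So $h_-=\max(-h,0)$ is Lipschitz and is supported where \eqref{eq:super} holds. Multiply \eqref{eq:super} by $h_-$ and by the square of a cutoff function, integrate by parts, and sum over the charts. With the Sobolev and H\"older inequalities we obtain
\[
\|h_-\|_{L^6}^2\leq C\int\gamma h_-^2\leq C\operatorname{vol}\{h<0\}^{1/4}\,\|h_-\|^2_{L^6}.
\]
The volume of $\{h<0\}$ tends to zero as $\sigma\to\sigma_0$, by convergence of $h$ in $L^p$. So $h_-=0$ if $\cU$ is small. The strong maximum principle applied to \eqref{eq:super} now gives $h>0$.
\end{proof}

\section{The examples}\label{sec:examples}

\subsection{The compact manifolds}
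Call $\sigma\in\cU$ \textit{integral} if
\[
\sigma=c\sum_{v\in\mathcal{V}}|v|\,\delta_{v/|v|},
\]
where $c>0$ and $\mathcal{V}=-\mathcal{V}$ is a finite set of primitive vectors that generates $\Z^3$.

\begin{theorem}\label{th:manifolds}
Let $\sigma$ be integral, and let $O\subseteq\s{S}^3$ be the complement of its atoms. There is a compact simply connected strictly nearly K\"ahler $6$-manifold $M_\sigma$, with an action of $\s{T}^3$ by automorphisms, in which a dense open set is a principal $\s{T}^3$-bundle over $O$ carrying the structure associated with $H_\sigma$ in Lemma~\ref{lemma:dictionary}.
\end{theorem}

\begin{proof}
Lemma~\ref{lemma:dictionary} applies by Lemmas~\ref{lemma:asymptotics} and~\ref{lemma:positive}.

\textit{The curvature near an atom.} Fix $v\in\mathcal{V}$. The formulas \eqref{eq:F} and \eqref{eq:phi} are $\s{SO}(3)$-equivariant, so we may rotate $v/|v|$ to $e_3$. We identify a punctured neighbourhood of the atom with part of the slice $\nu_3=w_0/3$, on which $r^3=w_0/w$. By Lemma~\ref{lemma:asymptotics}, the functions
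\[
y=(\nu_1,\nu_2,m)=\Bigl(\frac{w_0x_1}{3},\frac{w_0x_2}{3},\frac{w_0t}{2\sqrt3}\Bigr)+O(\rho^{5/3})
\]
are coordinates on this slice near the atom. Let $U(y)$ be the function obtained from $h_*/w_0$ through the linear part of this change of variables. Then \eqref{eq:hstar} becomes
\begin{equation}\label{eq:U}
\bigl(\partial_m^2+V_0^{ab}\partial_{\nu_a}\partial_{\nu_b}\bigr)U=-\frac{c|v|}{2\sqrt3}\,\delta_0.
\end{equation}
From \eqref{eq:V} we get
\begin{equation}\label{eq:VW}
\begin{aligned}
\hat V_{ab}&=V_0^{ab}+O(\rho^{2/3}),&\hat V_{a3}&=O(\rho^{-1/3}),&\hat V_{33}&=U+O(\rho^{-2/3}),\\
W_{ab}&=U(\cof V_0)_{ab}+O(\rho^{-2/3}),&W_{a3}&=O(\rho^{-1/3}),&W_{33}&=\det V_0+O(\rho^{2/3}),
\end{aligned}
\end{equation}
and $\det\hat V=U\det V_0+O(\rho^{-2/3})$.

These functions are homogeneous for $r\partial_r=3\nu\cdot\partial_\nu+4m\partial_m$, so differentiating one of them with respect to $\nu_3$ does not worsen its order. Let $F^0$ be the form \eqref{eq:F} of the model matrix $\operatorname{diag}(V_0,U)$. Then $F^0_a=0$, and on the slice
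\begin{equation}\label{eq:Fasymp}
F_a=O(\rho^{-4/3}),\qquad F_3-F_3^0=O(\rho^{-5/3}).
\end{equation}
The form $dF^0_3$ is the left side of \eqref{eq:U} times $d\nu_1\wedge d\nu_2\wedge dm$. The exponents in \eqref{eq:Fasymp} exceed $-2$, so the integral of $F$ over a small sphere about the atom is $\pm cv/(2\sqrt3)$.

These spheres generate $H_2(O,\Z)$. Hence, for $\s{T}^3=\R^3/\frac{c}{2\sqrt3}\Z^3$, there is a principal $\s{T}^3$-bundle $M^\circ\to O$ with a connection $\zeta$ of curvature $F$. We obtain a $\s{G}_2$-cone $\R^+\times M^\circ$.

\textit{Filling in the atoms.} The model matrix, with a connection $\zeta^0$ of curvature $F^0$, defines locally the product of a flat $3$-manifold and the Gibbons--Hawking metric with potential $U$. This potential has one centre and no constant term. Since $v$ is primitive, the period of the circle generated by $v$ equals the flux of $F^0_3$. So the Gibbons--Hawking factor is the flat $\C^2\setminus\{0\}$. The model $\s{G}_2$-structure $\phi^0$ thus extends smoothly when we add to each slice one orbit, a $2$-torus whose stabilizer is this circle. The distance to the added set is comparable to $\rho^{1/2}$. In the model metric, the forms $dy_i$ and $\zeta_3^0$ have norms comparable to $\rho^{1/2}$ and $\rho^{-1/2}$, while $d\nu_3$ and $\zeta_a^0$ have constant norm.

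Integrating \eqref{eq:Fasymp} radially gives a primitive of $F-F^0$. As the punctured ball is simply connected, we can identify the two bundles over it in such a way that
\[
\zeta_a-\zeta^0_a=O(\rho^{-1/3})\,dy,\qquad\zeta_3-\zeta_3^0=O(\rho^{-2/3})\,dy.
\]
We use this identification to add one orbit to $M^\circ$ at each atom, and we obtain a closed $6$-manifold $\overline M$.

Extend $y$ off the slice so that it is invariant under dilations, and write $\nu_3=e^{3\tau}w_0/3$. Then $e^{-3\tau}\phi$ is independent of $\tau$, and at $\tau=0$
\[
d\nu_a=dy_a+3y_a\,d\tau,\qquad dm=dy_3+4y_3\,d\tau,\qquad d\nu_3=w_0\,d\tau.
\]
Insert these formulas and \eqref{eq:VW} in \eqref{eq:phi}, and compare term by term with $\phi^0$, written in terms of $dy$ and $w_0\,d\tau$. The difference has norm at most $C\rho^{1/6}$, and its covariant derivative has norm at most $C\rho^{-1/3}$. Hence $\phi$ extends to a $\s{G}_2$-structure of class $C^{0,1/3}$ on $\R\times\overline M$. The forms $\phi$ and $\star\phi$ are continuous, and closed outside a submanifold of codimension four, so they are weakly closed.

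By Lemma~\ref{lemma:smooth}, $\phi$ is smooth in the harmonic atlas, and hence parallel. The torus and the dilations act by homotheties, so they act smoothly in this atlas. The generator $X$ of the dilations satisfies $\hat\nabla X=\operatorname{Id}$ and $|X|=r>0$ by continuity. So we have a Riemannian cone over the smooth hypersurface $M_\sigma=\{r=1\}$, which is homeomorphic to $\overline M$ and is strictly nearly K\"ahler.

Finally, $O$ is simply connected, so $\pi_1(M_\sigma)$ is generated by $\pi_1(\s{T}^3)\cong\Z^3$. The loop corresponding to $v\in\mathcal{V}$ contracts at the orbit added for $v$. Since $\mathcal{V}$ generates $\Z^3$, the manifold $M_\sigma$ is simply connected.
\end{proof}

\subsection{The totally geodesic tori}
Let $\s{Q}\subseteq\s{O}(3)$ be the group generated by $-\operatorname{Id}$ and the quarter turn about $e_3$. Let $\sigma$ be atomic and $\s{Q}$-invariant. At the points $(e_3,t)$ with $t>0$, symmetry gives $w_a=0$ and $\Gamma=\varrho\operatorname{Id}$ for some $\varrho>0$. Put
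\[
A_\sigma(t)=\varrho/w,\qquad q=G_{tt}/w=1-t^2h/w.
\]
Then $0<q<1$, and \eqref{eq:G} gives
\begin{equation}\label{eq:A}
A_\sigma^2=w^2\,\frac{4-q}{3q}.
\end{equation}
We can therefore define $\theta_\sigma(t)\in(0,\pi/2)$ by $\cos\theta_\sigma=w/A_\sigma$. Both $A_\sigma$ and $\theta_\sigma$ are analytic for $t>0$. They extend to $t=0$ with $\theta_\sigma(0)=0$. They are jointly continuous in $\sigma$ and $t\geq0$, because they involve only $w$ and $D^2G$.

\begin{proposition}\label{prop:tori}
Let $\sigma$ be integral and $\s{Q}$-invariant, and let $t>0$ be a critical point of $A_\sigma$. Then $M_\sigma$ contains an embedded flat $2$-torus of K\"ahler angle $\theta_\sigma(t)$ which is a maximal totally geodesic submanifold.
\end{proposition}

\begin{proof}
Let $\Sigma$ be an orbit, over the point of $O$ determined by $(e_3,t)$, of the subtorus generated by $\xi_1$ and $\xi_2$. It is an embedded flat torus. Put $C_{ab}=g(\xi_a,\xi_b)=(V^{-1})_{ab}$. By \eqref{eq:V}, $C_{ab}=A_\sigma\delta_{ab}$ along the axis $x=e_3$ of the chart. Since $\omega(\xi_1,\xi_2)=w$ there, the K\"ahler angle of $\Sigma$ is $\theta_\sigma(t)$.

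The functions $C_{ab}$ are even in $(x_1,x_2)$, by invariance under the half turn. Together with $A_\sigma'(t)=0$, this shows that $dC_{ab}=0$ along $\Sigma$. Commuting Killing fields satisfy $\nabla_{\xi_a}\xi_b=-\frac12\operatorname{grad}C_{ab}$, so $\Sigma$ is totally geodesic.

The tangent planes of $\Sigma$ have sectional curvature zero and are not totally real. By Proposition~\ref{prop:sphere}, they are not tangent to any totally geodesic submanifold of dimension $3$, $4$ or $5$. So $\Sigma$ is maximal.
\end{proof}

Critical points will come from the following change of sign.

\begin{lemma}\label{lemma:sign}
Let $\sigma$ be atomic and $\s{Q}$-invariant. For small $t>0$, the derivative $A_\sigma'(t)$ is negative if $e_3$ is an atom of $\sigma$, and positive otherwise. In particular, $A_\sigma$ has isolated critical points in $t>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:A},
\[
(\log A_\sigma)'=-\frac{th}{w}+\frac{2}{q(4-q)}\Bigl(\frac{t^2h}{w}\Bigr)',
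\]
and $q\to1$ as $t\to0$. If $e_3$ is not an atom, then $h$ is smooth and positive at $t=0$, and the right side is $th/(3w)+O(t^3)$. If $e_3$ is an atom, then $h=a/t+O(t^{-2/3})$ with $a>0$ by Lemma~\ref{lemma:asymptotics}, and the right side tends to $-a/(3w_0)$. The last statement follows from analyticity.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In this section all measures are positive, $\s{Q}$-invariant and belong to $\cU$.

\begin{lemma}\label{lemma:approx}
Every such measure is a limit in $\cY$ of atomic measures without an atom at $e_3$. It is also a limit of integral measures.
\end{lemma}

\begin{proof}
By \eqref{eq:weak}, weak approximation suffices. We first approximate by finite sums $\sum_y|y|\,\delta_{y/|y|}$, where $y$ runs over a union of free $\s{Q}$-orbits in $\R^3$. These have no atom at $e_3$.

For each nonzero $y\in\R^3$ there are primitive vectors $v_N\in\Z^3$ with $v_N/N\to y$. Indeed, if for instance $y_1\neq0$, take the first coordinate to be, up to sign, a prime asymptotic to $N|y_1|$, and take the second not divisible by this prime. Do this for one $y$ in each orbit. Let $\mathcal{V}$ consist of the $\s{Q}$-orbits of the resulting vectors together with $\pm e_1,\pm e_2,\pm e_3$, and let $c=1/N$. For large $N$ the orbits are free and disjoint, and the corresponding integral measures converge to the given sum.
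\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Say that an atomic measure $\sigma$ \textit{realizes} an open interval $I$ if $A_\sigma$ has a local extremum at some $t>0$ with $\theta_\sigma(t)\in I$. By Lemma~\ref{lemma:sign} such an extremum is strict, so all atomic measures close to $\sigma$ also realize $I$. In view of Lemma~\ref{lemma:approx}, Theorem~\ref{th:manifolds} and Proposition~\ref{prop:tori}, it is enough to find atomic measures that realize the required intervals. The resulting manifolds have non-constant curvature because they contain flat totally geodesic tori.

(i) Approximating $\sigma_0$, choose an atomic $\sigma$ without an atom at $e_3$. Choose $\lambda_0>0$ such that $\sigma+\lambda(\delta_{e_3}+\delta_{-e_3})\in\cU$ for $0\leq\lambda\leq\lambda_0$. Denote the associated functions by $A(\lambda,t)$ and $\theta(\lambda,t)$. By Lemma~\ref{lemma:sign}, there is $t_0>0$ such that $A(0,\cdot)$ is strictly increasing and $A(\lambda_0,\cdot)$ is strictly decreasing on $(0,t_0]$. Put
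\[
\theta_0=\min_{0\leq\lambda\leq\lambda_0}\theta(\lambda,t_0)>0.
\]

Let $I\subseteq(0,\theta_0)$ be a nonempty open interval, and let $\Omega$ be its preimage under $\theta$ in the rectangle $[0,\lambda_0]\times[0,t_0]$. For any value in $I$, the corresponding level set of $\theta$ is compact and separates the side $t=0$ from the side $t=t_0$. It therefore contains a connected set that meets the two sides $\lambda=0$ and $\lambda=\lambda_0$.

Suppose that no measure in the family realizes $I$. On any small rectangle contained in $\Omega$, each function $A(\lambda,\cdot)$ is then strictly monotone. Comparing its values at the two endpoints, we see by continuity that the direction of monotonicity does not depend on $\lambda$. So this direction is locally constant on $\Omega$, and hence constant on the connected set above. This contradicts the choice of $t_0$.

(ii) We show by induction on $n\geq0$ that some atomic $\sigma$ realizes $n$ disjoint intervals with closures in $(0,\pi/2)$. Given such a $\sigma$, choose $\delta\in(0,\pi/2)$ below all these intervals. Choose $0<t_1<t_2$ so small that $\theta_\sigma<\delta$ on $[0,t_2]$ and $A_\sigma$ is strictly monotone there.

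Take an atomic $\sigma'$ close to $\sigma$ that has an atom at $e_3$ if and only if $\sigma$ does not. This is possible either by adding small masses at $\pm e_3$ or by Lemma~\ref{lemma:approx}. If $\sigma'$ is close enough, it realizes the same $n$ intervals, $\theta_{\sigma'}<\delta$ on $[0,t_2]$, and $A_{\sigma'}(t_2)-A_{\sigma'}(t_1)$ has the same sign as for $\sigma$. By Lemma~\ref{lemma:sign}, the derivative of $A_{\sigma'}$ has the opposite sign near $t=0$. So $A_{\sigma'}$ has a local extremum in $(0,t_2)$, whose angle lies in $(0,\delta)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
If $d=2$, then by \eqref{eq:cone} the restriction of $\phi$ to $\hat\Sigma$ has norm $\cos\theta$, where $\theta$ is the K\"ahler angle. This restriction is parallel, so $\theta$ is constant.

If $d\geq3$ and $\Sigma$ is not Lagrangian, then $\Sigma$ has constant curvature one by Proposition~\ref{prop:sphere}. It thus contains a three-dimensional totally geodesic submanifold of curvature one, and Proposition~\ref{prop:aut} applies. The last statement follows because $\g{g}_2$ has rank two.
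\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $M$ be one of the manifolds of Theorem~\ref{th:A}, and let $\Sigma$ be one of its tori. We use the facts recalled in Subsection~\ref{subsec:cones}. The holonomy of $\hat M$ is $\s{G}_2$, and $\hat\Sigma$ is totally geodesic. It is not associative, since the restriction of $\phi$ has norm $\cos\theta<1$. A totally geodesic submanifold containing $\hat\Sigma$ is tangent to $\partial_r$, so it is an open part of the cone over a totally geodesic submanifold of $M$ containing $\Sigma$. Hence $\hat\Sigma$ is maximal.

By~\cite{JMS}, $\hat M$ has no totally geodesic hypersurfaces. By Theorem~\ref{th:B}, $M$ has no totally geodesic submanifolds of dimension four or five. So a totally geodesic submanifold of $\hat M$ of dimension four or five is tangent to $\partial_r$, and is an open part of the cone over a three-dimensional totally geodesic submanifold of $M$. The latter is Lagrangian by Theorem~\ref{th:B}, so its cone is coassociative.
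\end{proof}

\end{document}
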